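# The generic b-exponents of a reduced plane curve, and a counterexample to Yano's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, with multiplicities, the $b$-exponents of a generic member of any topological class of reduced plane curve singularities. This gives the generic Bernstein–Sato polynomial and the generic poles of the complex zeta function. The answer is Yano's generating series plus a correction expressed by colengths of complete ideals. The correction can be nonzero for irreducible curves. In particular, Yano's conjecture, which has been regarded as a theorem since 2021, fails for the characteristic sequence $(20;24,39)$.

## 1. Introduction

Let $\mathcal O=\mathbb C\{x,y\}$, with maximal ideal $\mathfrak m$, and let $\Omega=\mathcal O\,dx\wedge dy$. Let $f\in\mathcal O$ be reduced and singular. We exclude the trivial case of a node.

Let $\widetilde H''$ be the saturation of the Brieskorn lattice $\Omega/df\wedge d\mathcal O$ under $\partial_tt$. The *$b$-exponents* of $f$ are the $\mu$ eigenvalues of $\partial_tt$ on $\widetilde H''/t\widetilde H''$. The minimal polynomial of $-\partial_tt$ on this space is $b_f(s)/(s+1)$, where $b_f$ is the local Bernstein–Sato polynomial [M].

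Let $\pi:X\to(\mathbb C^2,0)$ be the minimal embedded resolution, with exceptional curves $E_i$ ($i\in I$) and valuations $v_i$. Put
$$N_i=v_i(f),\qquad A_i=1+\operatorname{ord}_{E_i}\pi^*(dx\wedge dy).$$
Let $G$ be the dual tree of the total transform. Besides $I$, it has one vertex, with $N=1$, for each branch of $f$. Let $\delta_i$ be the valency of $i$ in $G$. *Yano's series* is
$$Y(t)=t+\sum_{i\in I}(\delta_i-2)\,t^{A_i/N_i}\frac{1-t}{1-t^{1/N_i}} .$$
Yano [Y] conjectured that the $b$-exponents $\beta$ of a generic branch with given characteristic sequence satisfy $\sum t^\beta=Y(t)$. This form of his series is taken from [ACLM2].

### 1.1. Previous results

* Cassou-Noguès [CN] proved the conjecture for one characteristic exponent and treated certain Newton nondegenerate curves. Briançon, Granger, Maisonobe and Miniconi [BGMM] found the generic Bernstein–Sato polynomial in the semi-quasihomogeneous case.
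* Artal Bartolo, Cassou-Noguès, Luengo and Melle-Hernández [ACLM1] proved the conjecture for two characteristic exponents when the monodromy has simple eigenvalues.
* Blanco [B1] determined the poles of the complex zeta function of a generic branch. He deduced the conjecture for all branches whose monodromy has simple eigenvalues.
* The main theorem of [B2] asserts the conjecture for all branches, and it is currently quoted in that form (see, for example, [AM]).
* Determining the generic $b$-exponents of reducible curves is the *extended Yano problem* of [ACLM2]. That paper shows that $Y(t)$ can be wrong for reducible curves. It conjectures that $Y(t)$ is right when all monodromy eigenvalues other than $1$ are simple, and sketches a proof for at most two rupture vertices.
* For arbitrary curves, [B3] gives a large set of roots of $b_f$ common to a whole topological class.

### 1.2. New results

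Fix a rational number $\alpha\in(0,1)$ and put
$$V=\{i\in I:\alpha N_i\in\mathbb Z\}.$$
For $i\in V$, let $\nu_i=\alpha N_i-A_i$, and let $\theta_i$ be the number of neighbours of $i$ in $G$ that are not in $V$. Put
$$R=\{i\in V:\theta_i\ge3\},\qquad R^+=\{i\in R:\nu_i\ge0\}.$$

For $T\subseteq V$, delete the vertices of $T$ from $G$, keeping the open edges. Let $\kappa(T)$ be the number of resulting components that contain no vertex outside $V$. An edge with both ends in $T$ counts as such a component. Define
$$d(T)=\sum_{i\in T}(\delta_i-2)-\kappa(T),$$
$$\mathfrak a_T=\{g\in\mathcal O: v_i(g)>\nu_i\text{ for all }i\in T\},\qquad \ell(T)=\dim\mathcal O/\mathfrak a_T,$$
and
$$\boxed{\ \Delta(\alpha)=\max_{T\subseteq R^+}\bigl(d(T)-\ell(T)\bigr).\ }$$

Taking $T=\emptyset$ shows that $\Delta(\alpha)\ge0$. This number depends only on the topological type. Indeed, $\ell(T)=-\frac12Z\cdot(Z+K_\pi)$, where $K_\pi=\sum(A_i-1)E_i$ and $Z$ is the least anti-nef cycle with $Z\ge\sum_{i\in T}(\nu_i+1)E_i$.

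**Theorem A.** *In every topological class of reduced plane curve singularities, the $b$-exponents of a generic member satisfy*
$$\sum_\beta t^\beta=Y(t)+\sum_{0<\alpha<1}\Delta(\alpha)\,(t^{\alpha+1}-t^\alpha).\tag{1}$$
*For every member of the class, the multiplicity of $\alpha+1$ is at least, and that of $\alpha$ is at most, the value given by (1).*

**Theorem B.** *Yano's conjecture is false.*

1. *For the characteristic sequence $(20;24,39)$, realized by $(y^5-x^6)^4-x^{27}$, the coefficients of $t^{7/60}$ and $t^{67/60}$ in $Y(t)$ are $2$ and $0$. For every branch in this class, however, $7/60$ has multiplicity at most $1$ as a $b$-exponent, and $b_f(-67/60)=0$.*
2. *For every $k\ge2$ there are a class of branches with $k$ characteristic exponents and a number $\alpha$ whose multiplicity in $Y(t)$ is $k$, but whose generic multiplicity is $1$.*

Theorem B contradicts the main theorem of [B2]. We therefore give a short direct proof of part 1 in §2, independent of Theorem A. There is no conflict with [ACLM1] or [B1], since the eigenvalue involved is multiple.

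**Corollary C.** *Let $f$ be generic in its topological class.*

1. *The poles of the complex zeta function $\varphi\mapsto\int|f|^{2s}\varphi$ are the negative integers and the numbers $-\beta$, with $\beta>0$ not an integer, such that*
$$\sum_{i\in I:\ \beta N_i-A_i\in\mathbb Z_{\ge0}}(\delta_i-2)>0 .$$
2. *We have $b_f(s)=(s+1)\prod_\beta(s+\beta)^{m_\beta}$, the product being over the distinct exponents in (1). Here $m_\beta=2$ if $\beta<1$ and the monodromy has a nontrivial Jordan block for $e^{2\pi i\beta}$, and $m_\beta=1$ otherwise.*
3. *The $b$-exponents are given by $Y(t)$ if and only if $d(T)\le\ell(T)$ for all $\alpha$ and all $T\subseteq R^+$. This holds if all monodromy eigenvalues other than $1$ are simple.*

Theorem A solves the extended Yano problem. Corollary C(1) extends the generic pole theorem of [B1] to all reduced curves, and Corollary C(3) proves the conjecture of [ACLM2].

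### 1.3. The meaning of "generic"

Start with any member of the class. Choose coordinates in which $x=0$ is transversal to it, and write it as $u\prod_{k=1}^n(y-y_k)$. Here $u$ is a unit and the $y_k$ are Puiseux series in $x$ of order at least $1$. The conjugation $x^a\mapsto e^{2\pi ia}x^a$ permutes the $y_k$.

Fix $K\ge\max N_i$. Let $\Lambda$ be the space of tuples $\xi=(\xi_k)$ of Puiseux polynomials, with exponents in $[1,K]$, such that

* the map $y_k\mapsto\xi_k$ commutes with conjugation;
* $\operatorname{ord}(\xi_k-\xi_l)\ge\operatorname{ord}(y_k-y_l)$ for all $k,l$.

This vector space is finite-dimensional. Put
$$f_\xi=u\prod_k(y-y_k-\xi_k)\in\mathcal O.$$
Let $S\subseteq\Lambda$ be the Zariski open neighbourhood of $0$ on which all contact orders between roots are unchanged. The curves $f_\xi$, $\xi\in S$, all have the same topological type.

We prove (1) on a nonempty Zariski open subset of $S$. Since the starting curve is arbitrary, (1) then holds on a dense subset of the $\mu$-constant stratum of a versal deformation. This subset is also open, by the last assertion of Theorem A and the lower semicontinuity of the multiplicity of $\alpha\in(0,1)$ [V1, §11].

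## 2. Periods and the counterexample

Let $M$ be the Milnor fibre, and put $\lambda=e^{2\pi i\alpha}$. Let $H_\alpha\subseteq H_1(M,\mathbb C)$ be the generalized $\lambda$-eigenspace of the monodromy, and let $\mathsf N$ be the logarithm of the unipotent part of the monodromy. By A'Campo's formula [A],
$$\dim H_\alpha=\sum_{i\in V}(\delta_i-2).\tag{2}$$
For $\gamma\in H_\alpha$ and $\omega\in\Omega$ there is an expansion
$$\int_{\gamma(t)}\frac{\omega}{df}=\sum_{k\ge0}t^{\alpha+k-1}\bigl(a_k(\gamma,\omega)+a'_k(\gamma,\omega)\log t\bigr).$$
Consider the monodromy-invariant subspace
$$L=\{\gamma\in H_\alpha: a_0(\gamma,\omega)=a_0'(\gamma,\omega)=0\text{ for all }\omega\in\Omega\}.$$

The lattice $\widetilde H''$ is generated by the homogeneous terms of these expansions ([M], [V1, Thm. 13]). All $b$-exponents lie in $(0,2)$ [S]. Hence the generalized eigenspaces of $\partial_tt$ on $\widetilde H''/t\widetilde H''$ for $\alpha$ and $\alpha+1$ are dual to $H_\alpha/L$ and $L$, respectively. The nilpotent part of $\partial_tt$ corresponds to a nonzero multiple of $\mathsf N$. In particular,
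$$\operatorname{mult}(\alpha+1)=\dim L,\qquad \operatorname{mult}(\alpha)=\dim H_\alpha-\dim L.\tag{3}$$

**Proof of Theorem B(1).** The curve $(y^5-x^6)^4=x^{27}$ has the Puiseux root
$$y=x^{6/5}(1+x^{3/4})^{1/5}=x^{24/20}+\tfrac15x^{39/20}+\cdots .$$
So it is a branch with characteristic sequence $(20;24,39)$. Every such branch has multiplicity sequence $20$, then $4$ eight times, then $3,1,1,1$. The resolution data are as follows, with the two rupture divisors in bold.

| $i$ | 1 | 2 | 3 | 4 | 5 | **6** | 7 | 8 | 9 | 10 | 11 | 12 | **13** |
|---|---|---|---|---|---|---|---|---|---|---|---|---|---|
| $N_i$ | 20 | 24 | 48 | 72 | 96 | **120** | 124 | 128 | 132 | 135 | 268 | 404 | **540** |
| $A_i$ | 2 | 3 | 5 | 7 | 9 | **11** | 12 | 13 | 14 | 15 | 29 | 44 | **59** |
| $v_i(\mathfrak m)$ | 1 | 1 | 2 | 3 | 4 | **5** | 5 | 5 | 5 | 5 | 10 | 15 | **20** |

Take
$$\alpha=\frac7{60}=\frac{11+3}{120}=\frac{59+4}{540}.$$
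Then $V=\{6,13\}$ and $\dim H_\alpha=2$. The coefficients of $t^\alpha$ and $t^{\alpha+1}$ in $Y(t)$ are $2$ and $0$.

We use the standard resolution estimate [V2]: a term $t^{\beta-1}$, with or without a logarithm, can occur in a period of $g\,dx\wedge dy$ only if
$$\beta\ge\min\Bigl(1,\ \min_{i\in I}\frac{A_i+v_i(g)}{N_i}\Bigr).$$
For $g\in\mathfrak m$, the table shows that the right side is at least $16/120>\alpha$. Moreover, no logarithms occur, because the monodromy of a branch has finite order [Lê].

Thus $L$ is cut out in the two-dimensional space $H_\alpha$ by the single equation $a_0(\gamma,dx\wedge dy)=0$. Hence $\dim L\ge1$, and (3) gives the result. ∎

In this example two divisors compete for a single differential form. Theorem A says that shortages of this kind are the only obstruction to Yano's formula.

## 3. Cycles on the exceptional curves

In this section $f$ is arbitrary and $\alpha$ is fixed. The use of twisted homology on the exceptional curves follows [DM], [Lo2] and [B2].

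### 3.1. Decomposition of the Milnor fibre

Consider a punctured sphere with a rank one local system. We call a twisted $1$-homology class *peripheral* if it satisfies the following equivalent conditions.

* It is a combination of small loops around punctures with trivial local monodromy.
* It vanishes when those punctures are filled in.
* It maps to zero in Borel–Moore homology, that is, it annihilates compactly supported cohomology.

If further points are removed, every class lifts, and a lift is peripheral exactly when the original class is.

We recall the usual model of $M$ ([A], [EN]). It consists of disjoint subsurfaces $M_i$, one for each vertex of $G$, joined by annuli. Let $E_i^\circ$ be $E_i$ minus the other components of the total transform. For $i\in I$, the surface $M_i$ is, up to homotopy, an $N_i$-fold cyclic cover of $E_i^\circ$, and the monodromy acts as the generating deck transformation. Over an edge $ij$ lie $\gcd(N_i,N_j)$ annuli, permuted cyclically. A power of the monodromy is a product of powers of the Dehn twists about all the annuli, with nonzero exponents of the same sign.

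Let $\mathcal L$ be the local system of branches of $f^{-\alpha}$. For $i\in V$ it extends across $E_i^\circ$, and exactly $\theta_i$ of the punctures have nontrivial monodromy. Put
$$\Gamma_i=H_1(E_i^\circ,\mathcal L)\cong H_1(M_i)_\lambda,\qquad \Gamma_T=\bigoplus_{i\in T}\Gamma_i .$$
For $i\notin V$ the eigenspace $H_1(M_i)_\lambda$ is zero.

Let $P_i\subseteq\Gamma_i$ be the peripheral subspace. If $\theta_i=0$, then $P_i=\Gamma_i$. If $\theta_i>0$, Euler characteristics give
$$\dim\Gamma_i=\delta_i-2,\qquad\dim\Gamma_i/P_i=\theta_i-2.\tag{4}$$

Let $\iota:\Gamma_V\to H_\alpha$ be the natural map, and put $W=\iota(\bigoplus P_i)$. The space $W$ is spanned by classes $n_e$, one for each edge $e$ with both ends in $V$. Up to a scalar, $n_e$ is the image of the small loop around the node $e$ on either of the two curves through it.

Integrating $t^{-\alpha}\int_{\gamma(t)}\omega/df$ around a small circle gives, for $\gamma\in\Gamma_i$,
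$$a_0(\iota\gamma,\omega)=\langle\gamma,\omega\rangle:=\frac1{2\pi i}\int_{\operatorname{tube}(\gamma)}f^{-\alpha}\omega .$$
Here the tube is the Leray tube around $E_i^\circ$, and the identification of $\Gamma_i$ with $H_1(M_i)_\lambda$ is scaled accordingly. For $\omega=g\,dx\wedge dy$, the form $f^{-\alpha}\omega$ has order $v_i(g)-\nu_i-1$ along $E_i$. Therefore
$$\langle\Gamma_T,\mathfrak a_T\Omega\rangle=0.\tag{5}$$
Classes in the image of $\iota$ are eigenvectors, so their periods contain no logarithms.

**Lemma 1.**

1. *$\ker\iota\subseteq\bigoplus P_i$.*
2. *If $T\subseteq V$ and $\theta_i>0$ for all $i\in T$, then $\dim\iota(\Gamma_T)=d(T)$.*
3. *$\mathsf NH_\alpha\subseteq W$, and $\ker(\mathsf N|_{H_\alpha})=\iota(\Gamma_V)$.*

*Proof.* Put $M_T=\bigsqcup_{i\in T}M_i$. Since $H_2(M)=0$, the kernel of $H_1(M_T)\to H_1(M)$ is $H_2(M,M_T)$. A basis is given by the boundaries of those components of $\overline{M\setminus M_T}$ that do not meet $\partial M$. Taking $T=V$ proves part 1.

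Consider the part of $M$ over one component of $G\setminus T$. Its connected components are permuted cyclically, and their number is the gcd of the $N_j$ over the vertices in the closure of that component. So it contributes one dimension to the $\lambda$-part of the kernel if all these vertices lie in $V$, and nothing otherwise. The kernel on $\Gamma_T$ therefore has dimension $\kappa(T)$. With (4), this proves part 2.

The Dehn twist description gives $\mathsf N\gamma=\pm\sum_Cm_C(\gamma\cdot C)C$, where $C$ runs over the core circles of the annuli and $m_C>0$. Hence $\mathsf NH_\alpha\subseteq W$. If $\mathsf N\gamma=0$, intersecting with $\bar\gamma$ gives $\sum m_C|\gamma\cdot C|^2=0$. Then all $\gamma\cdot C$ vanish, so $\gamma$ comes from $\bigoplus H_1(M_i)$ by Mayer–Vietoris. Taking $\lambda$-parts proves part 3. ∎

### 3.2. The classes $n_e$ are always detected

**Lemma 2.** *For every $T\subseteq V$,*
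$$L\cap(\iota(\Gamma_T)+W)\subseteq\iota(\Gamma_T).$$
*In particular, $L\cap W=0$ and $L\subseteq\iota(\Gamma_V)$.*

*Proof.* Let $\chi$ be a linear form on $H_\alpha$ that vanishes on $\iota(\Gamma_T)$. For the first assertion, it suffices to find $\omega\in\Omega$ with $a_0(\cdot,\omega)=\chi$ on $\iota(\Gamma_T)+W$.

Put $J=V\setminus T$, $E_J=\sum_{j\in J}E_j$, $F=\operatorname{div}(\pi^*f)$ and $\mathcal M=\Omega^2_X(-\lfloor\alpha F\rfloor)$. The local vanishing theorem gives $R^1\pi_*\mathcal M=0$ [La, Thm. 9.4.1]. Hence every section of $\mathcal M(E_J)|_{E_J}$ lifts to a section of $\mathcal M(E_J)$ near $\pi^{-1}(0)$. By Hartogs' theorem the lift is a form $\omega\in\Omega$. The form $f^{-\alpha}\omega$ has no pole along $E_i$ for $i\in T$, so $\langle\Gamma_T,\omega\rangle=0$.

By adjunction, a section of $\mathcal M(E_J)|_{E_J}$ is a family of $1$-forms on the curves $E_j$ with values in
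$$\mathcal N_j=\mathcal O_X(-\lfloor\alpha F\rfloor)|_{E_j},$$
having at most simple poles, with opposite residues, at the nodes of $E_J$. Near such a node $e$, a branch of $f^\alpha$ trivializes this line bundle. In that trivialization the residue is $\pm a_0(n_e,\omega)/2\pi i$, where $n_e$ is taken with the corresponding branch.

Since $F\cdot E_j=0$, the degree of $\mathcal N_j$ is the sum of the fractional parts of $\alpha N_k$ over the neighbours $k$ of $j$. There are two cases.

* If $\theta_j>0$, this degree is positive. Then $H^1(E_j,\Omega^1\otimes\mathcal N_j)=0$, so the residues on $E_j$ can be prescribed arbitrarily.
* If $\theta_j=0$, a branch of $f^\alpha$ trivializes $\mathcal N_j$ globally. The only condition is that the residues sum to zero.

The residues prescribed by the numbers $\chi(n_e)$ satisfy the condition in the second case. Indeed, the small loops around all the punctures of $E_j^\circ$ sum to zero in $\Gamma_j$, and $\chi(n_e)=0$ when $e$ has an end in $T$. So the required $\omega$ exists.

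Taking $T=\emptyset$ gives $L\cap W=0$. Then $\mathsf NL\subseteq L\cap W=0$, and Lemma 1(3) gives $L\subseteq\iota(\Gamma_V)$. ∎

## 4. The deformation argument

The following proposition is the main step.

**Proposition 3.** *Let $f$ be generic and let $T\subseteq R$. Suppose there are non-peripheral classes $\gamma_i\in\Gamma_i$, one for each $i\in T$, such that*
$$\sum_{i\in T}\langle\gamma_i,\cdot\rangle=0\quad\text{on }\Omega.$$
*Then the annihilator of $\Gamma_T$ in $\Omega$ is exactly $\mathfrak a_T\Omega$.*

We prove it by moving one cluster of Puiseux roots of $f$, together with the roots of a test form that lie in the same cluster.

### 4.1. Puiseux charts

We use discs of Puiseux series, as in the tree model of [KL]. Let $p$ be a convergent Puiseux series of positive order, and let $\rho>0$ be rational. They define the *disc*
$$D=\{r:\operatorname{ord}(r-p)\ge\rho\},\qquad\rho_D=\rho .$$
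For $r\in D$, let $z(r)$ be the coefficient of $x^\rho$ in $r-p$.

Write $x=\tau^m$, with $m$ sufficiently divisible, and define
$$\phi_D(\tau,z)=(\tau^m,\ p+x^{\rho}z),\qquad v_D(g)=\tfrac1m\operatorname{ord}_\tau(g\circ\phi_D).$$
The valuation $v_D$ is defined on the fraction field of $\mathbb C\{\tau,y\}$, and
$$v_D(y-r)=\min(\rho,\operatorname{ord}(p-r)).$$

Let $U_D=\mathbb C\setminus\{z(y_k):y_k\in D\}$. The pullback of $\mathcal L$ extends across $\{0\}\times U_D$. Put $\Gamma_D=H_1(U_D,\mathcal L)$. For $\sigma\in\Gamma_D$ and $\omega\in\mathbb C\{\tau,y\}[1/f]\,dx\wedge dy$, expand
$$\phi_D^*(f^{-\alpha}\omega)=\sum_ax^ah_a(z)\,\frac{dx}x\wedge dz,
\qquad\text{and set}\qquad
\langle\sigma,\omega\rangle=\int_\sigma h_0(z)\,dz .$$
This is $1/(2\pi i\,m)$ times the integral of $f^{-\alpha}\omega$ over the tube $\{|\tau|=\varepsilon\}\times\sigma$. It vanishes when $f^{-\alpha}\omega$ is exact, and it does not depend on the choices of $p$ and $m$.

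The group $\mu_m$ of $m$-th roots of unity acts by $(\tau,y)\mapsto(\zeta\tau,y)$. It permutes conjugate discs and their homology groups, and $\langle\zeta_*\sigma,\omega\rangle=\langle\sigma,\zeta^*\omega\rangle$.

Every normalized divisorial valuation $v_i/v_i(x)$ is the restriction to $\mathcal O$ of some $v_D$ [FJ, Ch. 4]. Let $\mathcal D_i$ be the set of conjugates of such a disc. For $D\in\mathcal D_i$, the map $\phi_D$ lifts to $X$ away from finitely many points of $\{\tau=0\}$, and it induces a nonconstant rational map from the $z$-line to $E_i$. At a general point, a local equation of $E_i$ pulls back to $\tau^{m/v_i(x)}$ times a unit. Comparing orders of $dx\wedge dy$ gives
$$A_i=v_i(x)(1+\rho_D).\tag{6}$$

**Lemma 4.** *Let $i\in R$.*

1. *The spaces $\Gamma_i$ and $\bigoplus_{D\in\mathcal D_i}\Gamma_D$ define the same space of functionals on $\Omega$.*
2. *The functional of a non-peripheral class $\gamma\in\Gamma_i$ is defined by a $\mu_m$-invariant family $(\sigma_D)_{D\in\mathcal D_i}$ in which no $\sigma_D$ is peripheral.*

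*Proof.* After removing finitely many points from source and target, the maps above form a finite unramified covering $q:\bigsqcup U_D'\to E_i'$ with $q\zeta=q$. The tube over a cycle $\sigma$ maps to $m/v_i(x)$ times the tube over $q_*\sigma$. Hence
$$\langle\sigma,\omega\rangle=\langle q_*\sigma,\omega\rangle/v_i(x)\qquad(\omega\in\Omega).$$
All classes lift to the smaller open sets, and $q_*$ is onto by transfer. This proves part 1.

For part 2, take the appropriate multiple of the transfer of a lift of $\gamma$. It is invariant. If one component were peripheral, then all would be, since $\mu_m$ is transitive on $\mathcal D_i$. As $q$ is proper, $\gamma$ would then be peripheral. ∎

If $U_D$ is $\mathbb C$, or $\mathbb C$ minus a point, then all classes on it are peripheral. So for $i\in R$, every $D\in\mathcal D_i$ contains two roots of $f$ with contact order exactly $\rho_D$. We call discs with this property *branching discs*. There are finitely many of them, and they have $\rho_D\ge1$. Each persists over $S$, with centre $y_k+\xi_k$ for a root $y_k\in D$.

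### 4.2. The genericity condition

For a set $\mathcal D$ of branching discs, put $\Gamma_{\mathcal D}=\bigoplus_{D\in\mathcal D}\Gamma_D$. The rank of the pairing $\Gamma_{\mathcal D}\times\Omega\to\mathbb C$ for $f_\xi$ is the rank of the map that sends $\omega$ to the twisted de Rham classes of the forms $h_0\,dz$ on the $U_D$.

This map kills $\mathfrak m^j\Omega$ for some $j$ independent of $\xi$. The punctures of $U_D$ are distinct affine functions of $\xi\in S$, so the de Rham groups form an algebraic vector bundle on $S$. Each $h_0$ is the power $-\alpha$ of the leading coefficient of $f_\xi\circ\phi_D$ in $\tau$, times a rational function of $(\xi,z)$ that is regular off the punctures. The rank is therefore that of an algebraic map of vector bundles, and it is maximal on a nonempty Zariski open subset of $S$.

We call $f_\xi$ *generic* if this rank is maximal for every $\mathcal D$ and for each of the finitely many $\alpha$ with $V\ne\emptyset$. For the rest of §4, $f$ is such a curve and the $y_k$ are its roots. The space $\Lambda$ is unchanged by this renaming.

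The next lemma is the usual tangent space computation for determinantal loci.

**Lemma 5.** *Suppose that $\sigma\in\Gamma_{\mathcal D}$ annihilates $\Omega$, and that $\omega\in\Omega$ is annihilated by $\Gamma_{\mathcal D}$. Then*
$$\Bigl\langle\sigma,\ \sum_k\frac{\xi_k}{y-y_k}\,\omega\Bigr\rangle=0\qquad\text{for all }\xi\in\Lambda.$$

*Proof.* Put $f_s=u\prod(y-y_k-s\xi_k)$ for small $s$. Cycles in the $U_D$ persist, so $\Gamma_{\mathcal D}$ is identified with a fixed space. By homotopy, the pairings $\langle\ ,\ \rangle_s$ are computed by integrating $f_s^{-\alpha}\omega$ over compact twisted $2$-cycles independent of $s$.

Choose a finite-dimensional subspace of $\Omega$ that contains $\omega$ and surjects onto $\Omega/\mathfrak m^j\Omega$. On this subspace the pairing is a holomorphic matrix of constant rank. So $\omega$ extends to a holomorphic family $\omega_s$ with $\langle\Gamma_{\mathcal D},\omega_s\rangle_s=0$.

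Differentiating $\langle\sigma,\omega_s\rangle_s=0$ at $s=0$ gives
$$\langle\sigma,\dot\omega_0\rangle+\alpha\Bigl\langle\sigma,\sum_k\frac{\xi_k}{y-y_k}\,\omega\Bigr\rangle=0 .$$
The first term vanishes by the hypothesis on $\sigma$. ∎

We also need the following form of a classical fact about hypergeometric integrals (compare [DM, §2]).

**Lemma 6.** *Let $\Sigma\subset\mathbb C$ be finite, and let $h=\prod_{c\in\Sigma}(z-c)^{e_c}$ with arbitrary exponents. Suppose a twisted cycle $\sigma$ on $\mathbb C\setminus\Sigma$ satisfies*
$$\int_\sigma \frac{h\,dz}{z-c}=0\qquad\text{for all }c\in\Sigma.$$
*Then $\sigma$ is peripheral.*

*Proof.* On $\mathbb P^1$, consider the complex
$$\mathcal K=\bigl[\mathcal O_{\mathbb P^1}\xrightarrow{\,d+d\log h\,}\Omega^1(\log(\Sigma\cup\infty))\bigr].$$
Since $H^1(\mathcal O_{\mathbb P^1})=0$, the global logarithmic forms $dz/(z-c)$ span $\mathbb H^1(\mathcal K)$.

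Let $j$ be the inclusion of $\mathbb C\setminus\Sigma$. The morphisms $j_!j^*\mathcal K\to\mathcal K\to Rj_*j^*\mathcal K$ show that the image of compactly supported twisted cohomology in ordinary twisted cohomology lies in the image of $\mathbb H^1(\mathcal K)$. So $\sigma$ annihilates compactly supported cohomology. ∎

### 4.3. Proof of Proposition 3

One inclusion is (5). For the other, let $\omega=g\,dx\wedge dy$ be annihilated by $\Gamma_T$, and suppose that $g\notin\mathfrak a_T$.

Let $Z$ be the set of distinct Puiseux roots of $fg$. Take $m$ so divisible that $Z\subset\mathbb C\{\tau\}$, and write
$$\Phi:=gf^{-\alpha}=w\,x^a\prod_{r\in Z}(y-r)^{e_r},\qquad e_r=\operatorname{mult}_r(g)-\alpha\operatorname{mult}_r(f),$$
where $w$ is a unit.

Put $\mathcal D=\bigcup_{i\in T}\mathcal D_i$. By Lemma 4, $\Gamma_{\mathcal D}$ annihilates $\omega$. By the same lemma, there is an invariant $\sigma=(\sigma_D)\in\Gamma_{\mathcal D}$ that annihilates $\Omega$ and has no peripheral component.

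For $D\in\mathcal D$, put $\psi_D=\alpha v_D(f)-v_D(g)-1-\rho_D$. Then
$$\phi_D^*(f^{-\alpha}\omega)=x^{-\psi_D}\bigl(\Phi_D(z)+O(\tau)\bigr)\frac{dx}x\wedge dz,\tag{7}$$
where $\Phi_D$ is a nonzero constant times $\prod_{r\in Z\cap D}(z-z(r))^{e_r}$.

By (6), $v_i(x)\psi_D=\nu_i-v_i(g)$ for $D\in\mathcal D_i$. Since $g\notin\mathfrak a_T$,
$$\psi:=\max_{D\in\mathcal D}\psi_D\ge0 .$$
Among the discs attaining this maximum, choose $D_0$ with $\rho:=\rho_{D_0}$ as large as possible. Then
$$\psi_D<\psi\qquad\text{for all }D\in\mathcal D\text{ with }D\subsetneq D_0.\tag{8}$$

Fix $c\in\mathbb C$. Using the coordinate $z$ of $D_0$, put
$$D_0^c=\{r\in D_0:z(r)=c\},\qquad Z_c=Z\cap D_0^c,\qquad e_c=\sum_{r\in Z_c}e_r,$$
and
$$Q=x^{\psi+\rho}\sum_{r\in Z_c}\frac{e_r}{y-r}.$$
Note that $gQ\in\mathbb C\{\tau,y\}[1/f]$.

**Step 1: $\langle\sigma,Q\omega\rangle=0$.** We have
$$\sum_{\zeta\in\mu_m}\zeta^*Q=\sum_{r\in Z}\frac{e_r\xi_r}{y-r},\qquad\text{where}\quad \xi_r=\sum_{\zeta:\ r\in\zeta^*Z_c}\zeta^*(x^{\psi+\rho}).$$
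The map $r\mapsto\xi_r$ commutes with conjugation.

If $\operatorname{ord}(r-r')>\rho$, then $r$ and $r'$ belong to the same sets $\zeta^*Z_c$, so $\xi_r=\xi_{r'}$. Otherwise, because $\psi\ge0$,
$$\operatorname{ord}(\xi_r-\xi_{r'})\ge\psi+\rho\ge\operatorname{ord}(r-r').$$
Also $1\le\psi+\rho\le v_{D_0}(f)\le K$. Hence $(\xi_{y_k})_k\in\Lambda$.

Now split
$$\sum_\zeta(\zeta^*Q)\,\omega=\sum_{r\in Z}\frac{\operatorname{mult}_r(g)\,\xi_r}{y-r}\,\omega\ -\ \alpha\sum_k\frac{\xi_{y_k}}{y-y_k}\,\omega .$$
The coefficient of $dx\wedge dy$ in the first term is holomorphic in $(\tau,y)$ and invariant. So that term lies in $\Omega$ and is annihilated by $\sigma$. The second term is annihilated by $\sigma$ by Lemma 5. Since $\sigma$ and $\omega$ are invariant, the left side pairs with $\sigma$ to give $m\langle\sigma,Q\omega\rangle$. This proves Step 1.

**Step 2: only $D_0$ contributes to $\langle\sigma,Q\omega\rangle$.** By (7), $\langle\sigma_D,Q'\omega\rangle=0$ whenever $v_D(Q')>\psi_D$. Let $D\in\mathcal D$ with $D\ne D_0$. There are three cases.

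* Suppose $D\not\subseteq D_0$. Then $v_D(y-r)<\rho$ for all $r\in D_0$. Hence $v_D(Q)>\psi\ge\psi_D$.

* Suppose $D\subsetneq D_0$ and $D\not\subseteq D_0^c$. Then $v_D(y-r)=\rho$ for $r\in Z_c$. Hence $v_D(Q)\ge\psi>\psi_D$, by (8).

* Suppose $D\subseteq D_0^c$. Write
$$Q=x^{\psi+\rho}\frac{\partial_y\Phi}{\Phi}-Q',\qquad Q'=x^{\psi+\rho}\Bigl(\frac{\partial_yw}w+\sum_{r\in Z\setminus Z_c}\frac{e_r}{y-r}\Bigr).$$
The first summand contributes the exact form $-d(x^{\psi+\rho}\Phi\,dx)$. For $r\in Z\setminus Z_c$ we have $v_D(y-r)\le\rho$. Hence $v_D(Q')\ge\psi>\psi_D$, by (8).

In every case $\langle\sigma_D,Q\omega\rangle=0$.

**Step 3: conclusion.** In the chart of $D_0$,
$$Q=x^\psi\Bigl(\frac{e_c}{z-c}+O(\tau)\Bigr).$$
Steps 1 and 2, together with (7), give
$$e_c\int_{\sigma_{D_0}}\frac{\Phi_{D_0}(z)\,dz}{z-c}=0\qquad\text{for every }c\in\mathbb C.$$
Put $\Sigma=\{c:e_c\ne0\}$. The function $\Phi_{D_0}$ is a nonzero constant times $\prod_{c\in\Sigma}(z-c)^{e_c}$. Move $\sigma_{D_0}$ off $\Sigma$ and apply Lemma 6. It shows that $\sigma_{D_0}$ is peripheral, a contradiction. ∎

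## 5. Proof of Theorem A

**Proposition 7.** *For every $f$,*
$$\dim L\ge\max_{T\subseteq R}\bigl(d(T)-\ell(T)\bigr),$$
*and equality holds if $f$ is generic.*

*Proof.* Let $T\subseteq R$. The pairing $a_0$ on $\iota(\Gamma_T)\times\Omega$ has left kernel $L\cap\iota(\Gamma_T)$. By (5), its rank is at most $\ell(T)$. The inequality now follows from Lemma 1(2).

Let $f$ be generic. By Lemma 2, every $\gamma\in L$ can be written as $\iota(\sum\gamma_i)$. By Lemma 1(1), the classes $\bar\gamma_i\in\Gamma_i/P_i$ depend only on $\gamma$. Let $T$ be the set of $i$ for which $\gamma\mapsto\bar\gamma_i$ is not identically zero on $L$. By (4), $T\subseteq R$.

By construction, $L\subseteq\iota(\Gamma_T)+W$. Lemma 2 then gives $L\subseteq\iota(\Gamma_T)$. A general $\gamma\in L$ has $\bar\gamma_i\ne0$ for all $i\in T$, so the hypothesis of Proposition 3 holds. The pairing on $\iota(\Gamma_T)\times\Omega$ therefore has rank exactly $\ell(T)$, and its left kernel is $L$. Hence $\dim L=d(T)-\ell(T)$. ∎

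It remains to compare this maximum with $Y(t)$. Write $Y_\beta$ for the coefficient of $t^\beta$ in $Y(t)$.

Every centre blown up in the minimal resolution lies on the strict transform. By induction, $A_i\le N_i$ for all $i\in I$. So the exponents of $Y(t)$ lie in $(0,2)$, and $Y_1=1+\sum_{i\in I}(\delta_i-2)$ is the number of branches minus one. This is the multiplicity of the monodromy eigenvalue $1$, and hence of the $b$-exponent $1$.

Split $V=V^+\sqcup V^-$ according to whether $\nu_i\ge0$ or $\nu_i<0$, and put $R^-=R\cap V^-$. Then
$$Y_\alpha=\sum_{i\in V^+}(\delta_i-2),\qquad Y_{\alpha+1}=\sum_{i\in V^-}(\delta_i-2),\qquad Y_\alpha+Y_{\alpha+1}=\dim H_\alpha,\tag{9}$$
the last equality being (2).

For adjacent exceptional curves of the minimal resolution, Loeser [Lo2, Prop. II.3.1] proved that
$$A_j-N_jA_i/N_i<1.$$
If $i\in V^+$ and $j\in V$ are adjacent, this gives $\nu_j\ge N_jA_i/N_i-A_j>-1$, so $j\in V^+$. Thus $V^+$ and $V^-$ are unions of connected components of the forest spanned by $V$.

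By its definition, $d$ is additive over these components. The vertices of $V^-$ impose no condition in $\mathfrak a_T$. Finally, $d$ is monotone on subsets of $R$, by Lemma 1(2). Therefore
$$\max_{T\subseteq R}\bigl(d(T)-\ell(T)\bigr)=d(R^-)+\Delta(\alpha).\tag{10}$$

We claim that
$$d(R^-)=Y_{\alpha+1}.\tag{11}$$
Let $C$ be a component of $V^-$. Since $G$ is connected and has vertices outside $V$, some $i\in C$ has $\theta_i>0$. By (5), $\iota(\Gamma_i)\subseteq L$. Hence $\iota(P_i)\subseteq L\cap W=0$. Lemma 1 and (4) now give
$$d(\{i\})=\theta_i-2,\qquad\text{that is,}\qquad\kappa(\{i\})=\delta_i-\theta_i.$$
So each component of $G\setminus\{i\}$ that begins with a neighbour in $V$ has all its vertices in $V$. It follows that $i$ is the only vertex of $C$ with $\theta_i>0$. Since $C$ is a tree,
$$\sum_{j\in C}(\delta_j-2)=\theta_i-2=d(R\cap C).$$
Summing over $C$ proves (11).

Proposition 7, (10) and (11) give $\dim L\ge Y_{\alpha+1}+\Delta(\alpha)$, with equality for generic $f$. Together with (3) and (9), this proves Theorem A. ∎

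## 6. Consequences

### 6.1. Proof of Corollary C

**Part 1.** For a reduced plane curve, the poles of the complex zeta function are exactly the numbers $s_0-k$ with $b_f(s_0)=0$ and $k\in\mathbb Z_{\ge0}$ ([Lo1, Thm. 1.9]; see also [B1, §2.2]).

Let $\alpha$ be the fractional part of $\beta$. If $\beta>1$, then $-\beta$ is a pole exactly when $H_\alpha\ne0$. By (2) and $A_i\le N_i$, this is the stated condition.

If $\beta=\alpha$, the sum in the statement is $Y_\alpha$, and $-\alpha$ is a pole exactly when $Y_\alpha-\Delta(\alpha)>0$. So we must show that $Y_\alpha>0$ implies $\Delta(\alpha)<Y_\alpha$. For nonempty $T\subseteq R^+$ we have $\ell(T)\ge1$. Also, by (9) and (11),
$$d(T)+Y_{\alpha+1}=d(T\cup R^-)\le\dim H_\alpha=Y_\alpha+Y_{\alpha+1}.$$
Hence $d(T)-\ell(T)\le Y_\alpha-1$, as required.

**Part 2.** We have $\mathsf N^2=0$, $\mathsf NL=0$ and $\mathsf NH_\alpha\cap L\subseteq W\cap L=0$. So $\mathsf N$ vanishes on $L$, and it is nonzero on $H_\alpha/L$ exactly when it is nonzero on $H_\alpha$. The description preceding (3) now gives the multiplicities of the non-integral roots. For the exponent $1$, recall that the monodromy of a reduced plane curve is the identity on its generalized $1$-eigenspace [EN].

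**Part 3.** The criterion is immediate from Theorem A. If $\dim H_\alpha\le1$, then $d(T)\le1\le\ell(T)$ for every nonempty $T\subseteq R^+$. ∎

### 6.2. Branches, and the proof of Theorem B(2)

Consider a branch with rupture vertices $1,\dots,k$. We use the notation of [B1]: the semigroup generators are $\bar\beta_j$, and $e_j=\gcd(\bar\beta_0,\dots,\bar\beta_j)$ and $n_j=e_{j-1}/e_j$. Then $N_j=n_j\bar\beta_j$ and $v_j(\mathfrak m)=n_1\cdots n_j$.

Each rupture vertex has valency $3$. The gcds of $N_j$ with the multiplicities of its three neighbours are $\bar\beta_j$, $e_{j-1}$ and $e_j$. Therefore
$$R^+=\{j:\ \alpha N_j-A_j\in\mathbb Z_{\ge0},\ \ \alpha\bar\beta_j\notin\mathbb Z,\ \ \alpha e_{j-1}\notin\mathbb Z\}.$$
Yano's coefficient is $Y_\alpha=|R^+|$ [B1, §6.2], and our correction becomes
$$\Delta(\alpha)=\max_{T\subseteq R^+}\bigl(|T|-\ell(T)\bigr).$$
For example, when $k=2$, Yano's formula fails exactly when some $\alpha$ has $R^+=\{1,2\}$, $\nu_1<n_1$ and $\nu_2<n_1n_2$.

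Now choose distinct primes $p_2,\dots,p_k>7$ with $\sum1/p_j\le1/5$. Consider the branch
$$y=\sum_{j=1}^kx^{\rho_j},\qquad\rho_1=\frac65,\qquad\rho_j=\rho_{j-1}+\frac3{p_j}.$$
Put $p_1=5$, $b_0=1$, $b_j=p_1\cdots p_j$ and $n=b_k$. Then $n_j=p_j$, $e_j=n/b_j$, and
$$A_j=b_j(1+\rho_j),\qquad N_1=6n,\qquad N_j=p_jN_{j-1}+3n .$$

Take $\alpha=7/(3n)$. Then $\alpha N_1=14$ and $\alpha N_j=p_j\,\alpha N_{j-1}+7$. So $\alpha N_j$ is an integer prime to $p_j$, and hence $\alpha\bar\beta_j\notin\mathbb Z$. Also $\alpha e_{j-1}=7/(3b_{j-1})\notin\mathbb Z$. Finally,
$$\frac{\nu_1}{b_1}=\frac35,\qquad\frac{\nu_j}{b_j}=\frac{\nu_{j-1}}{b_{j-1}}-\frac1{p_j}\Bigl(3-\frac7{b_{j-1}}\Bigr).$$
It follows that $0\le\nu_j<b_j=v_j(\mathfrak m)$ for all $j$.

Thus $R^+=\{1,\dots,k\}$, and $\mathfrak a_T=\mathfrak m$ for every nonempty $T\subseteq R^+$. So $Y_\alpha=k$ and $\Delta(\alpha)=k-1$. By Theorem A, the generic multiplicity of $\alpha$ is $1$. ∎

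### 6.3. Comparison with a published computation

The class of $y^4-x^6$ has one rupture vertex, with $(N,A,\delta)=(12,5,4)$. For $\alpha=5/12$ we get $d=2$ and $\ell=1$, so $\Delta(5/12)=1$. All other corrections vanish. Theorem A therefore replaces one of the two copies of $5/12$ in $Y(t)$ by $17/12$. This is exactly the extra generic root $-17/12$ found by computer in [ACLM2].
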